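# The spectra of positive operators on Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which subsets of the plane are spectra of positive operators on complex Banach lattices. A compact set of maximal modulus 1 occurs if and only if it is symmetric about the real axis, its unimodular part is cyclic, and it has at most parabolic contact with the unit circle. Every such set is the spectrum of a positive contraction on each space $\ell^p$. We also answer the 1992 question of Huijsmans and de Pagter in the negative: there is an irreducible positive contraction on $\ell^p$ with spectrum $\{1\}$ which does not dominate the identity.

## 1. Introduction

Let $T$ be a positive operator on a complex Banach lattice with spectral radius $r(T)=1$. Perron–Frobenius theory asks what positivity forces on the spectrum $\sigma(T)$.

### Previous results

The spectrum is invariant under conjugation and contains 1. A central question since the 1960s was whether its intersection with the unit circle $\mathbb T$ is *cyclic*, that is, contains all integer powers of its elements. This was proved under growth conditions by Lotz [12], Krieger [11] and Scheffold [16]. Glück [6] unified several of these conditions as (WS)-boundedness. Dobrick [4] recently proved cyclicity in full generality.

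In the converse direction, Glück [7] showed that every finite union of finite subgroups of $\mathbb T$ is the peripheral spectrum of an irreducible stochastic operator on $\ell^1$. For matrices, prescribing the whole spectrum is the nonnegative inverse eigenvalue problem; see [2, 10].

A second long-standing problem concerns the smallest possible spectrum. Huijsmans and de Pagter [9] asked whether $T\ge0$ and $\sigma(T)=\{1\}$ imply $T\ge I$. The answer is yes for lattice homomorphisms [15], in finite dimensions and under growth conditions on the negative powers [17], and when $n\|(T-I)^n\|^{1/n}\to0$ [5]. Counterexamples were known only for cones that are not lattice cones; see Badea and Glück [1].

### New results

**Theorem A.** *Let $K\subset\mathbb C$ be compact with $\max_{\lambda\in K}|\lambda|=1$, and put $\Gamma=K\cap\mathbb T$. The following are equivalent.*

**(a)** *$K$ is the spectrum of a positive operator on a complex Banach lattice.*

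**(b)** *$K$ is invariant under conjugation, $\Gamma$ is cyclic, and there is $c>0$ such that*
$$1-|\lambda|\ge c\,\operatorname{dist}(\lambda,\Gamma)^2\qquad(\lambda\in K).\tag{1}$$

**(c)** *There is a stochastic matrix on a countably infinite set, with a strictly positive stationary probability $\pi$, whose spectrum on $\ell^p(\pi)$ is $K$ for every $1\le p\le\infty$.*

By scaling, this describes all spectra of positive operators apart from the trivial case $\{0\}$. Since $\ell^p(\pi)$ is isometrically lattice isomorphic to $\ell^p$, each $K$ in (b) is the spectrum of a positive contraction on $\ell^p$. Condition (1) is automatic when $\Gamma=\mathbb T$.

Cyclicity is thus not the only restriction beyond symmetry. For example, $\{1\}\cup\{(1-n^{-3})e^{\pm i/n}:n\ge2\}$ is not the spectrum of any positive operator. On the other hand, $\{1,\lambda,\bar\lambda\}$ occurs for every $|\lambda|<1$. For non-real $\lambda$ with $\operatorname{Re}\lambda<-1/2$, no nonnegative matrix of any size has this spectrum, because an irreducible block would have negative trace.

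**Theorem B.** *There is a stochastic matrix $T$ on a countably infinite set, with all entries strictly positive and with a stationary probability $\pi$, such that $T-I$ is compact and quasinilpotent on $\ell^p(\pi)$ for every $1\le p\le\infty$. In particular $\sigma(T)=\{1\}$ and $\|T\|=1$, but $T\not\ge I$.*

The necessity of (b) comes from a quantitative form of cyclicity.

**Theorem C.** *Let $T\ge0$ with $r(T)=1$, and let $\Sigma\subset\mathbb T\setminus\sigma(T)$ be compact. There is $c>0$ such that, for $\rho\ge0$, $\theta\in\mathbb R$ and $k\in\mathbb Z$,*
$$\rho e^{i\theta}\in\sigma(T),\quad e^{ik\theta}\in\Sigma\quad\Longrightarrow\quad k^2(1-\rho)\ge c .$$

The case $\rho=1$ is Dobrick's theorem. Our proof shares two ingredients with [4]: conjugation by the signum of an eigenvector, and subharmonicity, used here through the three circles theorem. The constructions rest on Lemma 3.1, an entrywise relative of Herrero's theorem [8] that a normal operator with connected spectrum containing 0 is a norm limit of nilpotents. Neither result is used in the proofs. Standard facts on Banach lattices are in [14].

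## 2. The necessary conditions

**Lemma 2.1.** *Let $(L_l)_{l\in\mathbb Z}$ be bounded operators on a complex Banach lattice $E$ such that $\sum g_lL_l\ge0$ whenever the trigonometric polynomial $g(\zeta)=\sum g_l\zeta^l$ is nonnegative on $\mathbb T$. Suppose that $r(L_0)\le1$, that $s>0$ is an approximate eigenvalue of $L_1$, and that $\|L_{\pm k}\|\le e^{-b}$ for some $k\ge1$ and $b>0$. Then*
$$s^{k^2}\le\tfrac56\,(1+\|L_0\|)^{2/b}.$$

*Proof.* Passing to the bidual of an ultrapower preserves positivity and operator norms. So we may assume that $E$ is Dedekind complete and that $L_1z=sz$ with $z\ne0$. The operator $\sum g_lL_l$ is real whenever $g$ is real-valued. Hence $L_{-l}=\overline{L_l}$ and $L_{-1}\bar z=s\bar z$. Put $u=|z|$.

*Twisting.* Identify the principal ideal $E_u$ with the continuous functions on an extremally disconnected compact space, so that $u=1$ and $z$ is unimodular. Choose unimodular step functions $z_j\to z$ uniformly. Write $z_j=\sum_a\zeta_au_a$ with disjoint components $u_a$ of $u$. Let $P_a$ be the band projection generated by $u_a$. Add the complementary band projection to this list, with $\zeta_a=1$, and put $U_j=\sum\zeta_aP_a$.

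Then $|U_jx|=|x|$ and $|(U_j-U_{j'})x|\le\|z_j-z_{j'}\|_\infty|x|$, and likewise for the inverses. So $U_j$ converges in norm to an invertible isometry $U$ with $Uu=z$ and $U^{-1}u=\bar z$. If $g\ge0$, then
$$\sum_lg_lU_j^{-l}L_lU_j^l=\sum_{a,a'}P_a\Big(\sum_lg_l(\bar\zeta_a\zeta_{a'})^lL_l\Big)P_{a'}\ge0,$$
because rotations of $g$ are nonnegative. The same inequality therefore holds with $U$ in place of $U_j$.

Put $C_l=\frac12(U^{-l}L_lU^l+U^lL_{-l}U^{-l})$. The inequalities $1\pm\cos k\phi\ge0$ and $1-\cos k\phi\le k^2(1-\cos\phi)$ give
$$X:=\tfrac12(L_0+C_k)\ge0,\qquad Y:=\tfrac12(L_0-C_k)\ge0,$$
$$C_1\le X+(1-2k^{-2})Y\le X+2^{-1/k^2}Y .$$
Since $C_1u=su$, we obtain
$$s\le r(X+2^{-1/k^2}Y).\tag{2}$$

*Interpolation.* For complex $w$ we have $\|(X+wY)^n\|\le\|(X+|w|Y)^n\|$. Apply the three circles theorem to $(X+wY)^n$ between the radii $1/2$ and $1$, take $n$-th roots and let $n\to\infty$. As $r(X+Y)\le1$, (2) yields
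$$s^{k^2}\le r(X+\tfrac12Y)=\tfrac34\,r(L_0+\tfrac13C_k).$$

Next, $|C_kx|\le(X+Y)|x|=L_0|x|$. So $\|(L_0+wC_k)^n\|$ is at most $(10/9)^n\|L_0^n\|$ on $|w|=1/9$, and at most $(1+\|L_0\|)^n$ on $|w|=e^b$. The three circles theorem now gives
$$r(L_0+\tfrac13C_k)\le\tfrac{10}9(1+\|L_0\|)^\beta,\qquad\beta=\frac{\log3}{b+\log9}\le\frac2b .\qquad\square$$

**Proof of Theorem C.** The spectrum is symmetric and contains 1, so we may assume that $\Sigma=\overline\Sigma$ and $k\ge1$. The compact set $\{\zeta\lambda-1:\zeta\in\Sigma,\ \lambda\in\sigma(T)\}$ lies in the open left half-plane. Cauchy's formula with a fixed contour gives $b>0$ such that
$$\|e^{t(\zeta T-I)}\|\le e^{-bt}\qquad(\zeta\in\Sigma)$$
for all large $t$. Also $\|e^{t(T-I)}\|=e^{o(t)}$. Fix such a $t$ with
$$\tfrac56\big(1+\|e^{t(T-I)}\|\big)^{2/(bt)}\le\tfrac9{10}.$$
This $t$ depends only on $T$ and $\Sigma$.

Given $\theta$, it suffices to treat the largest $\rho$ with $\rho e^{i\theta}\in\sigma(T)$. This is a boundary point of the spectrum, hence an approximate eigenvalue. Put $L_l=\exp(t(e^{-il\theta}T-I))$. For $g\ge0$,
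$$\sum_lg_lL_l=e^{-t}\sum_n\frac{t^n}{n!}\,g(e^{-in\theta})\,T^n\ge0 .$$
Lemma 2.1 with $s=e^{-t(1-\rho)}$ gives $k^2(1-\rho)\ge t^{-1}\log(10/9)$. $\square$

**Proof of (a)⇒(b).** Symmetry holds because $T$ is real. Cyclicity is Theorem C with $\rho=1$ and $\Sigma$ a point.

To prove (1), assume $\Gamma\ne\mathbb T$, and let $\Sigma\subset\mathbb T\setminus\Gamma$ be a closed arc of length $\ell>0$. Each element of $\Gamma$ generates a group that misses $\Sigma$, so the orders of these elements are bounded. Thus there is $h\ge1$ with $\omega^h=1$ for all $\omega\in\Gamma$.

Let $\lambda=\rho\omega e^{i\phi}\in K$ with $\omega\in\Gamma$ and $0<|\phi|\le\ell/h$. Some positive multiple $k$ of $h$ satisfies $k|\phi|\le2\pi$ and $(\omega e^{i\phi})^k=e^{ik\phi}\in\Sigma$. Theorem C gives $1-\rho\ge c\phi^2/(4\pi^2)$, and this also holds for $\phi=0$. Since $|\lambda-\omega|^2\le2(1-\rho)+2\phi^2$, these points satisfy (1). By compactness, the remaining points of $K$ stay away from $\mathbb T$. $\square$

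As a by-product, the lemma removes the growth assumption from the classical cyclicity theorem for semigroups [13, C-III.2.10].

**Corollary 2.2.** *Let $G$ generate a positive $C_0$-semigroup on a complex Banach lattice, with spectral bound $s(G)>-\infty$. If $\beta\in\mathbb R$ and $s(G)+i\beta\in\sigma(G)$, then $s(G)+ik\beta\in\sigma(G)$ for all $k\in\mathbb Z$.*

*Proof.* Assume $s(G)=0$. By [13, C-III.1], $0\in\sigma(G)$, and on the right half-plane the resolvent is the improper Laplace integral of the semigroup. Hence $L_l=(1+il\beta-G)^{-n}$ satisfies
$$\sum_l g_lL_l=\int_0^\infty\frac{t^{n-1}e^{-t}}{(n-1)!}\,g(e^{-i\beta t})\,e^{tG}\,dt\ge0\qquad(g\ge0).$$
We have $r(L_l)\le1$, and 1 is an approximate eigenvalue of $L_1$. If $\pm ik\beta\notin\sigma(G)$, then $\|L_{\pm k}\|\le e^{-bn}$ for some $b>0$ and all large $n$, while $\|L_0\|=e^{o(n)}$. Letting $n\to\infty$ in Lemma 2.1 gives $1\le5/6$. $\square$

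## 3. Nilpotent matrices that are almost diagonal

A *weighted set* is a finite or countable set $F$ with a strictly positive probability vector $\pi$. Products carry product weights. For matrices, inequalities, $|A|$ and $\bar A$ are understood entrywise. Put
$$\|A\|_\infty=\sup_x\sum_y|A_{xy}|,\qquad\|A\|_*=\max\Big\{\|A\|_\infty,\ \sup_y\frac1{\pi_y}\sum_x\pi_x|A_{xy}|\Big\}.$$
The matrices with $\|A\|_*<\infty$ form a Banach algebra. By interpolation, $\|A\|_*$ dominates the operator norm on every $\ell^p(\pi)$. It is unchanged when $\pi$ is multiplied by a constant.

We use the following terms.

- A matrix $M$ is *Markov* if $M\ge0$, $M\mathbf1=\mathbf1$ and $\pi M=\pi$. Then $\|M\|_*=1$.
- $\Pi$ is the Markov projection all of whose rows equal $\pi$.
- A *generator* is a real matrix $A$ with $\|A\|_*<\infty$, nonnegative off-diagonal entries, and $A\Pi=\Pi A=0$. It is *full* if all its off-diagonal entries are strictly positive.

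If $A$ is a generator, then $e^A$ is Markov. So is $I+A$, provided the diagonal entries of $A$ are at least $-1$.

**Lemma 3.1.** *For every $\gamma\in(0,1)$ there are a set $J=\{0,\dots,n\}$ with $n\ge1$, a matrix $D=\operatorname{diag}(d_0,\dots,d_n)$ with $d_0=1$ and $0\le d_j\le1$, a real nilpotent $n\times n$ matrix $N$, and a strictly positive stochastic matrix $W$ on $J$, such that $N_0=N\oplus0$ and $N_1=1\oplus N$ satisfy*
$$|N_0-D|+|N_1-D|\le\gamma W,\qquad W_{j0}\ge1-\gamma\quad(j\in J).\tag{3}$$

We always weight $J$ by the stationary probability $w$ of $W$. Then $W$ is Markov and $w_0\ge1-\gamma$.

*Proof.* Put $\eta=\gamma^2/12$ and fix an integer $m>8/\eta$.

*Step 1: a polynomial.* Write $f[\omega,\xi]=(f(\omega)-f(\xi))/(\omega-\xi)$, regarded as a polynomial in two variables. For $q_M(z)=(z+\dots+z^M)/M$ we have
$$q_M[\omega,\xi]=\frac1M\sum_{a,b\ge0,\ a+b<M}\omega^a\xi^b .$$
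With normalized measure on $\mathbb T$, this kernel has norm at most 1 in $L^2(\mathbb T^2)$. For $\omega\in\mathbb T\setminus\{1\}$,
$$|q_M(\omega)|\le\frac2{M|1-\omega|},\qquad\int_{\mathbb T}|q_M[\omega,\xi]|^2\,d\xi\le\frac4{M|1-\omega|^2}.$$

We choose polynomials $f_k=q_{M_k}$ and arcs $\mathbb T=U_0\supset U_1\supset\dots\supset U_m$ around 1 such that, with $V_k=U_{k-1}\setminus U_k$:

- $|f_k|\le1/m$ off $U_{k-1}$, and $|f_k-1|\le1/m$ on $U_k$;
- the $L^2$ norm of $f_k[\cdot,\cdot]$ off $V_k\times V_k$ is less than $1/m$.

Given $U_{k-1}$, this is achieved by taking first $M_k$ large and then $U_k$ small.

Let $f=\frac1m\sum_{k=1}^mf_k$. Define $d=(k-1)/m$ on $V_k$ and $d=1$ on $U_m$. Then $f(0)=0$, and $|f-d|\le2/m$ on $\mathbb T$.

*Step 2: a complex nilpotent matrix.* Let $\nu>\deg f$. Multiplication by $f$ on $\mathbb C[z]/(z^\nu)$ is nilpotent. Describe a class by the values of its representative of degree less than $\nu$ at the $\nu$-th roots of unity. In these coordinates the multiplication has the matrix
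$$\widetilde N_{\omega\xi}=f(\omega)\delta_{\omega\xi}-\nu^{-1}\xi\,f[\omega,\xi].$$
It suffices to check this for $f=z^l$. Multiplying $g=\sum_{j<\nu}g_jz^j$ by $z^l$ gives the representative $z^lg-z^\nu\sum_{a<l}g_{\nu-l+a}z^a$. Now insert $g_j=\nu^{-1}\sum_\xi g(\xi)\xi^{-j}$.

By discrete Parseval, $H_k=(\nu^{-1}|f_k[\omega,\xi]|)$ has Hilbert–Schmidt norm at most 1. By convergence of Riemann sums, its part off $V_k\times V_k$ has Hilbert–Schmidt norm less than $1/m$ when $\nu$ is large. The sets $V_k$ are disjoint, so $\sum_kH_k$ has Euclidean operator norm at most 2. Hence $|\widetilde N-\operatorname{diag}d|$ has Euclidean operator norm at most $4/m$.

*Step 3: a real matrix with small row errors.* The matrix
$$N=\begin{pmatrix}\operatorname{Re}\widetilde N&-\operatorname{Im}\widetilde N\\\operatorname{Im}\widetilde N&\operatorname{Re}\widetilde N\end{pmatrix}$$
is nilpotent of size $n=2\nu$. Put $D'=\operatorname{diag}(d,d)$ and $H=|N-D'|$. Then $r(H)\le8/m<\eta$. The strictly positive vector $v=\sum_{j\ge0}\eta^{-j}H^j\mathbf1$ satisfies $Hv\le\eta v$. After conjugating $N$ by $\operatorname{diag}v$, we therefore have $\|N-D'\|_\infty\le\eta$.

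Order the coordinates so that the entries of $D'$ are $1=d_0\ge\dots\ge d_{n-1}$, and put $d_n=0$. For $0\le t\le1$, the eigenvalues of $D'+t(N-D')$ lie in the union of the closed discs of radius $\eta$ about $d_0,\dots,d_{n-1}$. By continuity, each component of this union contains an eigenvalue of $N$, hence contains 0. So the union is connected and contains 0, which gives $d_j-d_{j+1}\le2\eta$ for $j<n$. Thus $\|N_0-D\|_\infty\le\eta$ and $\|N_1-D\|_\infty\le3\eta$.

*Step 4: the matrix $W$.* The row sums of $\gamma^{-1}(|N_0-D|+|N_1-D|)$ are at most $\gamma/3$. Add a strictly positive matrix to bring them up to $\gamma$, and then add $1-\gamma$ to each entry of column 0. $\square$

## 4. Removing eigenvalues

If $A$ is a generator, then $N_0\otimes A$ is nilpotent and close to the generator $D\otimes A$. Its negative off-diagonal entries can be covered by a small multiple of $W\otimes\Pi$, which annihilates it from both sides. We iterate this observation, using $N_1$ to preserve a chosen part of the spectrum. Matrices on a subset are extended by zero.

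**Proposition 4.1.** *Let $A$ be a full generator on a finite weighted set $F$. Let $R$ be a real projection with $R\Pi=\Pi R=0$, and let $S$ be a Markov permutation matrix with $S^h=I$. Assume that $A,R,S$ commute, and let $\varepsilon>0$.*

*Then there are a countably infinite weighted set $\Omega\supset F$, whose weights on $F$ are proportional to the given ones, and a full generator $Q$ on $\Omega$ such that:*

1. *$QR=RQ=AR$.*
2. *On every $\ell^p(\pi)$, $Q$ is compact and $Q(I-R)$ is quasinilpotent.*
3. *$\|Q-Q^\circ\|_*\le\varepsilon$, where $Q^\circ=d_0A\oplus\dots\oplus d_nA\oplus0$ for some $d_j\in[0,1]$.*
4. *$S$ extends to a Markov permutation $\widetilde S$ of $\Omega$ that commutes with $Q$ and satisfies $\widetilde S^h=I$.*

*Proof.* Fix positive numbers $\delta_1,\delta_2,\dots$ with a small sum $s$. We construct finite weighted sets $(F_k,\pi_k)$ and commuting real matrices $X_k,B_k,R_k,S_k$ on them such that:

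- $B_k$ and $A_k:=X_k+B_k$ are full generators;
- $R_k$ is a projection with $R_k\Pi_k=\Pi_kR_k=0$, and $S_k$ is a Markov permutation;
- $X_k(I-R_k)$ is nilpotent.

Start with $F_0=F$, $X_0=0$, $B_0=A$, $R_0=R$ and $S_0=S$.

*The inductive step.* Write $\delta=\delta_{k+1}$. Choose $\gamma\le2^{-k-1}$ so small that both $\gamma|B_kR_k|$ and $\gamma|B_k(I-R_k)|$ are at most $\frac\delta2\Pi_k$. Apply Lemma 3.1, and let $e=\operatorname{diag}(1,0,\dots,0)$. On $F_{k+1}=J\times F_k$ define
$$\begin{aligned}X_{k+1}&=e\otimes X_k+N_0\otimes B_k(I-R_k)+N_1\otimes B_kR_k,\\B_{k+1}&=\delta(W\otimes\Pi_k-I),\qquad R_{k+1}=e\otimes R_k,\qquad S_{k+1}=I\otimes S_k.\end{aligned}$$

Both $X_{k+1}$ and $R_{k+1}$ are annihilated from either side by $I\otimes\Pi_k$. Hence they commute with $B_{k+1}$ and are annihilated from either side by $\Pi_{k+1}$. Since $N_1e=eN_1=e$,
$$X_{k+1}R_{k+1}=R_{k+1}X_{k+1}=e\otimes A_kR_k.\tag{4}$$
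Clearly $S_{k+1}$ commutes with the other three matrices.

By (3),
$$X_{k+1}=e\otimes A_k+(D-e)\otimes B_k+Z,\qquad|Z|\le\tfrac\delta2\,W\otimes\Pi_k.\tag{5}$$
So $A_{k+1}$ is a full generator. Moreover, its off-diagonal entries on $\{0\}\times F_k$ are at least those of $A_k$.

Finally,
$$X_{k+1}(I-R_{k+1})=e\otimes X_k(I-R_k)+N_0\otimes B_k(I-R_k)+(N_1-e)\otimes B_kR_k .$$
Expand a high power of this sum into words. The second tensor factors commute. A word that contains the third summand and one of the first two vanishes, since $R_k(I-R_k)=0$. The second and third summands are nilpotent. A word containing the first summand sufficiently often vanishes, because $X_k(I-R_k)$ is nilpotent. Any other sufficiently long word in the first two summands contains a long run of the second, and vanishes too. So the sum is nilpotent, and the step is complete.

*The limit.* Identify $F_k$ with $\{0\}\times F_k\subset F_{k+1}$, and put $\Omega=\bigcup F_k$. Dividing $\pi_k$ by the product of the numbers $w_0$ from the first $k$ steps gives consistent weights. Their total mass is at most $\prod_{k\ge1}(1-2^{-k})^{-1}<\infty$. Normalize them to a probability $\pi$ on $\Omega$.

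For $k\ge1$ we have $\|B_k\|_*\le2\delta_k$. Let $Q^\circ=D\otimes A$, with $D$ from the first step. Then (5) gives
$$\|A_1-Q^\circ\|_*\le3\delta_1,\qquad\|A_{k+1}-A_k\|_*\le2\delta_k+3\delta_{k+1}\quad(k\ge1).$$
Thus $A_k$ converges to a generator $A_\infty$ with $\|A_\infty-Q^\circ\|_*\le5s$. Since off-diagonal entries increase, $A_\infty$ is full, and its off-diagonal entries on $F$ are at least those of $A$.

Under our identifications $R_k=R$. From (4) and $B_{k+1}R=-\delta_{k+1}R$ we get $A_\infty R=RA_\infty=AR-sR$. Put
$$Q=A_\infty+sR .$$
If $s$ was chosen small enough in terms of $A$, $R$ and $\varepsilon$, then $Q$ is a full generator satisfying 1 and 3. The permutations $S_k$ extend one another and give 4.

The operator $Q$ is a norm limit of finite-rank operators. Since $B_k\to0$, the compact operator $Q(I-R)$ is the norm limit of the nilpotent operators $X_k(I-R_k)$. A nonzero spectral value would be isolated. Its Riesz projection would be the limit of the corresponding Riesz integrals of these nilpotent operators, all of which are zero. This is impossible, so 2 holds. $\square$

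**Proof of Theorem B.** Take two points of equal weight, $A=\Pi-I$, $R=0$, $S=I$ and $\varepsilon=1/4$. The diagonal entries of $Q$ are at least $-3/4$. So $T=I+Q$ is Markov with all entries strictly positive, and $T-I$ is compact and quasinilpotent. Every diagonal entry of $T$ is less than 1, so $T\not\ge I$. $\square$

## 5. Eigenvalues with parabolic contact

The operator in Theorem A(c) will be an infinite direct sum, so we need uniform resolvent bounds. The delicate case is that of eigenvalues approaching a point of a finite set $\Gamma$ as tangentially as (1) permits.

Let $(A_j)$ be a $\|\cdot\|_*$-bounded sequence of matrices, on possibly different weighted sets. Call it *asymptotically quasinilpotent* if
$$\inf_{l\ge1}\ \limsup_j\|A_j^l\|_*^{1/l}=0.$$
This says that it is quasinilpotent in the Banach algebra of bounded sequences modulo null sequences.

An *$(x,\omega,h)$-system* consists of a full generator $A$ on a finite weighted set, a Markov permutation $S$ that commutes with $A$ and satisfies $S^h=I$, and a complex rank-one projection $P$ with
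$$P\bar P=\bar PP=P\Pi=\Pi P=0,\qquad AP=PA=xP,\qquad SP=PS=\omega P.$$

**Proposition 5.1.** *Let $c>0$ and $\omega^h=1$. For all sufficiently small $x\in\mathbb C$ with $\operatorname{Re}x<0$ and $\operatorname{Re}x\le-c(\operatorname{Im}x)^2$, one can choose an $(x,\omega,h)$-system with generator $A_x$, in such a way that $(A_{x_j})$ is asymptotically quasinilpotent whenever $x_j\to0$.*

We construct random walks on $\mathbb Z\times F$ whose spectra shrink to 0 while their drift and variance hardly change.

For a finite weighted set $F$, consider smooth $2\pi$-periodic matrix functions $a(\alpha)=\sum_ka_ke^{ik\alpha}$ with the submultiplicative norm $\|a\|=\big\|\sum_k|a_k|\big\|_*$. Wiener's lemma, applied to $\det(z-a)$, gives
$$\lim_l\|a^l\|^{1/l}=\max_\alpha r(a(\alpha)).\tag{6}$$

Call $a$ a *walk* if the $a_k$ are real, all their entries except the diagonal of $a_0$ are nonnegative, and $a(0)$ is a full generator. Then 0 is a simple eigenvalue of $a(0)$ with spectral projection $\Pi$. Near $\alpha=0$ it continues to a smooth simple eigenvalue $\mu_a(\alpha)$ with smooth spectral projection $p_a(\alpha)$. Replacing $\alpha$ by $-\alpha$ conjugates both.

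**Lemma 5.2.** *Let $a$ be a walk on $F$, and let $\eta>0$. There are $J$ and $D$ as in Lemma 3.1 and a walk $\tilde a$ on $J\times F$ such that*
$$\|\tilde a-D\otimes a\|<\eta,\qquad\max_\alpha r(\tilde a(\alpha))<\eta,\qquad|\mu_{\tilde a}^{(j)}(0)-\mu_a^{(j)}(0)|<\eta\quad(j=1,2).$$

*Proof.* Write $\mu=\mu_a$ and $p=p_a$, and take $\alpha\in[-\pi,\pi]$.

*Step 1: a substitute for $\Pi$.* Let $\chi$ be a smooth even cutoff, supported in $[-2,2]$ and equal to 1 on $[-1,1]$. For large $L$ put $\varrho(\alpha)=\chi(L\alpha)(p(\alpha)-\Pi)$. Its Fourier coefficients $\varrho_k$ are real. Let $u_k$ be the least number with $|\varrho_k|\le u_k\Pi$. The sequence $u$ is rapidly decreasing.

As $L\to\infty$, both $\varrho$ and $\varrho'$ stay bounded and their supports shrink, so they tend to 0 in $L^2$. Hence $\sum u_k\to0$. Fix $L$ with $\sum u_k<1/2$ and $|\mu(\alpha)|<\eta/4$ for $|\alpha|\le1/L$.

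Let $v=\sum_{j\ge0}(2u)^{*j}$, where $*$ denotes convolution. Then $v\ge0$, $v_0\ge1$ and $u*v\le v/2$. Writing hats for Fourier series, $\hat v=(1-2\hat u)^{-1}$ is smooth. Choose a strictly positive, rapidly decreasing sequence $b$ with $|a_k|\le b_k\Pi$. Choose a smooth $\psi$ supported in $[-1/L,1/L]$ with nonnegative Fourier coefficients and $\psi_0>0$, for example the convolution square of an even bump function.

Let $\varphi$ be the multiple of $\psi\hat v\hat b$ with $\varphi(0)=1$. Its Fourier coefficients satisfy $\varphi_k\ge2c_0b_k$ for some $c_0>0$, and $\sum_ju_j\varphi_{k-j}\le\varphi_k/2$. In particular $|\varphi|\le1$. The smooth function $\kappa=\varphi p=\varphi\Pi+\varphi\varrho$ therefore satisfies
$$\kappa_k\ge\tfrac12\varphi_k\Pi\ge c_0|a_k|,\qquad\sum_k\kappa_k=\Pi .$$

*Step 2: the new walk.* Let $0<\delta<\eta/4$. Apply Lemma 3.1 with $\gamma\le c_0\delta/2$, and put
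$$\tilde a(\alpha)=N_0\otimes a(\alpha)+\delta\,(W\otimes\kappa(\alpha)-I).$$
Since $|(N_0-D)\otimes a_k|\le\frac\delta2W\otimes\kappa_k$, this is a walk, and $\|\tilde a-D\otimes a\|\le3\delta<\eta$.

For $|\alpha|>1/L$, the matrix $\tilde a(\alpha)+\delta I$ is nilpotent. For $|\alpha|\le1/L$, it commutes with $I\otimes p(\alpha)$ and is nilpotent on the kernel of this projection. On the range, $\tilde a(\alpha)$ acts as $G(\mu(\alpha),\varphi(\alpha))$, where
$$G(y,z)=yN_0+\delta(zW-I).$$
We have $\|G(\mu(\alpha),\varphi(\alpha))\|_\infty\le2|\mu(\alpha)|+2\delta<\eta$. This proves the bound on the spectral radius.

*Step 3: the derivatives.* Keep $\delta$ fixed, and let $|y|<\delta/10$ and $|z-1|<1/10$. Let $W^\circ$ be the matrix with ones in column 0 and zeros elsewhere. By (3),
$$\big\|G(y,z)-\big(yD+\delta(zW^\circ-I)\big)\big\|_\infty\le3\delta\gamma .$$

Put $\Delta=\operatorname{diag}(1,4,\dots,4)$ and apply Gershgorin's theorem to $\Delta^{-1}G\Delta$. The disc of row 0 lies within $12\delta\gamma$ of $y+\delta(z-1)$. For small $\gamma$ it lies in $|\zeta|<\delta/4$, while all the other discs lie in $|\zeta+\delta|<\delta/2$. So $G(y,z)$ has exactly one eigenvalue $\Lambda(y,z)$ in $|\zeta|<\delta/4$. It is simple, hence holomorphic in $(y,z)$, and
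$$\Lambda(0,1)=0,\qquad|\Lambda(y,z)-y-\delta(z-1)|\le12\delta\gamma .$$

Near $\alpha=0$ we have $\mu_{\tilde a}=\Lambda(\mu,\varphi)$. By Cauchy's estimates, as $\gamma\to0$ its first two derivatives at 0 tend to those of $\mu+\delta(\varphi-1)$. The function $\varphi$ does not depend on $\delta$ or $\gamma$. So it suffices to choose first $\delta$ and then $\gamma$ small. $\square$

**Proof of Proposition 5.1.** Start with $a^{(0)}(\alpha)=e^{i\alpha}-1$ on a one-point set. Lemma 5.2 gives walks $a^{(m)}$ on sets $F_m$, with eigenvalue branches $\mu_m$ and projections $p_m$, and integers $l_1,l_2,\dots$, such that
$$\|a^{(m)}\|<3,\qquad\|(a^{(m)})^{l_j}\|<j^{-l_j}\quad(1\le j\le m),\tag{7}$$
$$|\mu_m'(0)-i|<\tfrac12,\qquad|\mu_m''(0)|<2 .$$
Indeed, $\|(D\otimes a)^l\|=\|a^l\|$. So a sufficiently small $\eta<1/(m+1)$ preserves the finitely many strict inequalities already obtained, and (6) supplies $l_{m+1}$.

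The function $\operatorname{Re}\mu_m$ is even. Hence there is $\alpha_m\in(0,1]$ such that $\mu_m$ and $p_m$ are defined on $[0,\alpha_m]$, and there
$$\operatorname{Im}\mu_m(\alpha)\ge\alpha/2,\qquad|\operatorname{Re}\mu_m(\alpha)|\le\alpha^2 .$$

Write $x=-s+ib$, so that $s>0$ and $s\ge cb^2$. We may assume $b\ge0$: otherwise construct a system for $(\bar x,\bar\omega,h)$ and replace $P$ by $\bar P$. For small $x$ choose $m=m(x)$ with $c|x|\le\alpha_m$, in such a way that $m(x)\to\infty$ as $x\to0$.

If $b>0$, put
$$n=\lceil8\pi/(cb)\rceil,\qquad\alpha=2\pi/n,\qquad\tau=b/\operatorname{Im}\mu_m(\alpha).$$
Then $n\ge3$ and $cb/8\le\alpha\le cb/4\le\alpha_m$. It follows that $\tau\le16/c$ and $|\tau\operatorname{Re}\mu_m(\alpha)|\le2b\alpha\le s/2$. If $b=0$, take $\tau=0$ and any $n\ge3$ with $\alpha=2\pi/n\le\alpha_m$. In both cases $\vartheta=\tau\mu_m(\alpha)-x$ is real and lies in $[s/2,3s/2]$.

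Let $V_n$ be the cyclic shift on $\mathbb Z_n$, with uniform weights. Let $q_n(\zeta)$ be its spectral projection for the eigenvalue $\zeta$. On $\mathbb Z_n\times F_m\times\mathbb Z_h$ define
$$A_x=\tau\sum_kV_n^k\otimes a^{(m)}_k\otimes I+\vartheta(\Pi-I),$$
$$S=I\otimes I\otimes V_h,\qquad P=q_n(e^{i\alpha})\otimes p_m(\alpha)\otimes q_h(\omega).$$
The generator $A_x$ is full because $\vartheta>0$. The numbers $1,e^{i\alpha},e^{-i\alpha}$ are distinct, so $P$ is annihilated from either side by $\Pi$ and by $\bar P$. Also $A_xP=PA_x=(\tau\mu_m(\alpha)-\vartheta)P=xP$. This is therefore an $(x,\omega,h)$-system.

The map $a\mapsto\sum_kV_n^k\otimes a_k\otimes I$ is a contractive homomorphism, and $\vartheta\to0$ as $x\to0$. By (7), $\|A_x\|_*$ stays bounded and
$$\limsup_{x\to0}\|A_x^{l_j}\|_*^{1/l_j}\le\frac{16}{cj}\qquad\text{for every }j.\qquad\square$$

## 6. Completion of the proof of Theorem A

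The implication (c)⇒(a) is trivial. Assume (b). Being closed and cyclic, $\Gamma$ is either $\mathbb T$ or a finite union of finite groups.

### Step 1: local families

Given an $(x,\omega,h)$-system and $\varepsilon>0$, apply Proposition 4.1 with $R=P+\bar P$. Put
$$Q_y=Q+(y-x)P+\overline{(y-x)P}.$$
The generator $Q$ is full and $P$ has finitely many nonzero entries. So for $y$ close to $x$, the matrix $Q_y$ is a generator commuting with $\widetilde S$, and $\|Q_y-Q^\circ\|_*\le2\varepsilon$.

Let $g(y)=e^y$. If all diagonal entries of $A$ exceed $-1$ and $\varepsilon$ is small, we may instead take $g(y)=1+y$. In either case $\widetilde Sg(Q_y)$ is Markov.

This operator acts on the ranges of $P$ and $\bar P$ as multiplication by $z=\omega g(y)$ and by $\bar z$. On $\ker R$ it is the product of two commuting operators, one with $h$-th power $I$ and one with spectrum $\{1\}$.

Use $z$ as the parameter. We obtain a closed disc $O_\lambda$ of positive radius about $\lambda=\omega g(x)$, and a norm-continuous family of Markov matrices $T_{\lambda,z}$, $z\in O_\lambda$. On every $\ell^p(\pi)$,
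$$z\in\sigma(T_{\lambda,z})\subset\{z,\bar z\}\cup\{\zeta:\zeta^h=1\}.\tag{8}$$

### Step 2: the choice of systems

For each $\lambda\in K\setminus\Gamma$ we choose such a family, with all $h$-th roots of unity lying in $\Gamma$, so that the following holds.

**(U)** For every $\zeta\notin K$ there is $t_0>0$ such that the inverses $(\zeta-T_{\lambda,z})^{-1}$ exist and are uniformly bounded in $\|\cdot\|_*$ for $|\lambda|>1-t_0$ and $z\in O_\lambda$.

*The case $\Gamma=\mathbb T$.* Put $t=1-|\lambda|$. Choose $n\ge3$ and an $n$-th root of unity $\omega$ such that $\lambda/\omega=1-t+tu$ with $|u|<1/2$. On $\mathbb Z_n$ let $P=q_n(e^{2\pi i/n})$, whose entries have modulus $1/n$. Put
$$A=t\,(\Pi+uP+\bar u\bar P-I),$$
and let $S$ be the power of $V_n$ with $SP=\omega P$.

This is a $(\lambda/\omega-1,\omega,n)$-system with $\|A\|_*\le2t$, and the diagonal entries of $A$ exceed $-1$. Use $g(y)=1+y$ and a small $\varepsilon\le t/2$. Then $\|T_{\lambda,z}-\widetilde S\|_*\le3t$. For $|\zeta|\ne1$ we have $\|(\zeta-\widetilde S)^{-1}\|_*\le|1-|\zeta||^{-1}$, so (U) follows from the Neumann series.

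*The case of finite $\Gamma$.* First let $\lambda$ lie in a sufficiently small neighbourhood of a point $\omega\in\Gamma$. Let $h$ be the order of $\omega$, and write $\lambda=\omega e^x$ with $x$ small. By (1),
$$-\operatorname{Re}x\ge1-|\lambda|\ge c|\lambda-\omega|^2\ge\tfrac c4|x|^2 .$$
Use the system of Proposition 5.1 for the constant $c/4$, with $g(y)=e^y$ and $\varepsilon=|x|$.

For every other $\lambda\in K\setminus\Gamma$, choose $n\ge3$ such that $\lambda$ is interior to the convex hull of the $n$-th roots of unity. Write $\lambda=\sum_{j<n}m_je^{2\pi ij/n}$ with $m_j>0$ and $\sum m_j=1$. Use
$$A=\sum_jm_jV_n^j-I,\qquad P=q_n(e^{2\pi i/n}),\qquad S=I,\qquad h=1,\qquad g(y)=1+y.$$

To verify (U), take any $\lambda_j\in K\setminus\Gamma$ with $|\lambda_j|\to1$, and any $z_j\in O_{\lambda_j}$. After passing to a subsequence, $\lambda_j\to\omega\in\Gamma$ and $T_{\lambda_j,z_j}=\widetilde S_je^{Q_j}$, where
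$$\|Q_j-Q_j^\circ\|_*\to0,\qquad\|(Q_j^\circ)^l\|_*\le\|A_{x_j}^l\|_*\quad(l\ge1).$$

Work in the algebra of bounded sequences modulo null sequences. By Proposition 5.1, $(Q_j)$ is quasinilpotent there. It commutes with $(\widetilde S_j)$, whose $h$-th power is the identity. So the spectrum of $(T_{\lambda_j,z_j})$ in this algebra consists of $h$-th roots of unity, and does not contain $\zeta$. Hence $\zeta-T_{\lambda_j,z_j}$ is invertible for large $j$, with uniformly bounded inverses. As the original sequence was arbitrary, (U) follows.

### Step 3: the direct sum

For each $j\ge0$, cover the compact set
$$K_j=\{\lambda\in K:2^{-j-1}\le1-|\lambda|\le2^{-j}\}$$
by finitely many discs $O_\lambda$ with $\lambda\in K_j$. For each selected disc choose a countable dense subset of $O_\lambda\cap K$. Let $T$ be the direct sum of:

- the matrices $T_{\lambda,z}$, for all selected $\lambda$ and $z$;
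- one cyclic shift $V_n$ for each $n$ such that all $n$-th roots of unity lie in $\Gamma$;
- the identity on a countably infinite weighted set.

Weight the disjoint union by a strictly positive convex combination of the individual weights. Then $T$ is a Markov matrix on a countably infinite weighted set.

Fix $p\in[1,\infty]$. The permutation summands together have spectrum $\Gamma$. By (8), $\sigma(T)$ therefore contains a dense subset of $K$, and so contains $K$.

Conversely, let $\zeta\notin K$. All but finitely many selected $\lambda$ satisfy $|\lambda|>1-t_0$, and (U) bounds the resolvents of the corresponding summands. For each remaining $\lambda$, (8) and the symmetry of $K$ show that $\zeta-T_{\lambda,z}$ is invertible for all $z$ in the compact set $O_\lambda\cap K$. These inverses are bounded by continuity. So the resolvents of all summands at $\zeta$ are uniformly bounded, and $\zeta\notin\sigma(T)$. Hence $\sigma(T)=K$. $\square$
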